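\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bJ}{\mathbf J}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{O(R_0^{-\infty})}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[A Finite-Size Criterion for the Gap and Its Stability]{A Finite-Size Criterion for the Spectral Gap and the Stability of Interacting Topological Insulators and Superconductors}
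\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study interacting lattice fermions in dimensions $d\ge1$. The interaction may be strong, and the Hamiltonian need be neither translation invariant nor frustration free. We prove a finite-size criterion for the spectral gap. It asks, for boxes in a bounded range of sizes, that a state whose energy cannot be lowered appreciably inside the box carries almost no information in the middle of the box. Under this condition the ground state is unique and gapped, and it remains so under every weak quasi-local perturbation. Conversely, the criterion holds for every gapped invertible ground state which is not at a level crossing. This includes all the gapped free-fermion systems of the periodic table. In two dimensions the criterion yields a gap for all twisted boundary conditions, and hence a robust many-body Chern number.
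\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The periodic table \cite{KitaevPT,RSFL} lists the phases of free fermions which cannot be deformed into one another while the system stays insulating. Its entries are indices of Fredholm operators, and therefore survive disorder. This was first understood for the quantum Hall effect \cite{BES,ASS}. Katsura and Koma \cite{KK} gave index formulas for the whole table and proved their robustness by a homotopy argument. Chung and Shapiro \cite{CS} recently showed that, in a suitable space of gapped systems, the indices are complete.

A homotopy argument is useful only if a small perturbation of an insulator is again an insulator. For a gapped one-particle Hamiltonian this is elementary. For interacting electrons it is a basic open problem, because a weak local perturbation has a norm proportional to the volume. Accordingly, many-body theories of the Hall conductance take the gap as a hypothesis. Niu, Thouless and Wu \cite{NTW} need it for all twisted boundary conditions. The quantization theorems \cite{HM,BBDF} need it uniformly in the volume. The hypothesis cannot be verified in general, since the existence of a gap is undecidable \cite{CPW}. Moreover, a gap alone does not imply stability \cite{MZ}.

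Two classes of Hamiltonians have been brought under control. The first consists of weakly interacting fermions, for which the one-particle gap persists \cite{GMP,HastingsFF,DS,Koma}; see \cite{MMMTW} for a recent application. The second consists of frustration-free Hamiltonians, whose ground states minimize every local term. For these there are finite-size criteria for the gap \cite{Knabe,Nachtergaele,GM}, and the gap is stable under local indistinguishability conditions \cite{Yarotsky,BHM,MZ,NSYbulk}. Frustration-freeness is not generic, and it is conjectured to exclude a nonzero Hall conductance at finite range; see \cite{KF,BDF} for partial results. For general gapped Hamiltonians, robustness is known up to long but finite times \cite{YL}.

In this paper we prove a finite-size criterion and a stability theorem which need neither weak coupling nor frustration-freeness, in every dimension. To our knowledge they are the first of this generality. The criterion is a ground-state counterpart of the constructive criterion of Dobrushin and Shlosman for classical Gibbs measures \cite{DoSh}. We also show that it is not restrictive for invertible phases, which are the interacting analogues of the entries of the periodic table. Phases with anyons, and insulators with only a mobility gap, are not covered.

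The proof converts the criterion into a dissipative dynamics which can only lower the energy, and only in steps of a definite size. Every state of sufficiently low energy is stationary for this dynamics. We show that the dynamics has just one stationary state, and the gap follows.

The sections are arranged as follows. Section~\ref{sec:model} defines the model and the criterion, and Sec.~\ref{sec:results} states the results. We construct energy-lowering operators in Sec.~\ref{sec:lower} and the dynamics in Sec.~\ref{sec:cool}. The gap is proved in Sec.~\ref{sec:gap}, its stability in Sec.~\ref{sec:homotopy}, and the converse in Sec.~\ref{sec:inv}. Appendices~\ref{app:filter} and~\ref{app:LR} contain the locality estimates.

\section{Interacting Lattice Fermions}\label{sec:model}

\subsection{Hamiltonians and Ground States}

Let $\LL$ be $\Z^d$ or a torus $(\Z/L\Z)^d$, with the maximum distance. We write $B_r(x)$ and $B_r(\Lambda)$ for the $r$-neighborhoods of a site and of a set. Each site carries finitely many fermion modes. The modes in $\Lambda$ generate the algebra $\cA(\Lambda)$, and $\cA=\cA(\LL)$. An even operator commutes with every operator of disjoint support. Quantum spin systems can be treated in the same way, with all operators regarded as even.

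Fix $0<b\le1$. A Hamiltonian is a formal sum
\begin{equation}
H=\sum_{x\in\LL}h_x,\qquad h_x=\sum_{r\ge0}h_{x,r},\qquad
\|H\|_b:=\sup_{x,r}e^{r^b}\|h_{x,r}\|<\infty,
\end{equation}
where $h_{x,r}\in\cA(B_r(x))$ is even and self-adjoint. Hopping, pairing, many-body interactions and bounded disorder are all allowed. We write $\tau_t(X)=e^{itH}Xe^{-itH}$.

A state $\omega$ is a \emph{ground state} if $\omega(X^*[H,X])\ge0$ for all local $X$. Ground states exist. In the GNS representation of a ground state, $\tau_t$ has a nonnegative generator which annihilates the cyclic vector \cite{BR}. We say that $\omega$ has a \emph{gap} $\gamma$ if the spectral subspace of this generator for $[0,\gamma)$ is one-dimensional. On a torus, a unique ground state with a gap has the usual meaning.

\subsection{Local Ground States}

An \emph{operation} in a finite set $\Lambda$ is a finite family $\bA=(A_i)$ of even or odd elements of $\cA(\Lambda)$ with $\sum_iA_i^*A_i=1$. The energy which it extracts is the self-adjoint operator
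\begin{equation}
\Delta_{\bA}:=\sum_iA_i^*[A_i,H],
\end{equation}
which is formally $H-\sum_iA_i^*HA_i$. A state $\varphi$ is a \emph{$\delta$-ground state in $\Lambda$} if $\varphi(\Delta_{\bA})\le\delta$ for every operation in $\Lambda$. Mixtures of such states have the same property. Nothing is required outside $\Lambda$, so arbitrary boundary conditions are included.

For $\theta,\delta>0$ we consider the following condition at scale $R$.

\smallskip\noindent
(C$_R$) Let $x\in\LL$, and let $\cE$ be the matrix algebra of an auxiliary system. Let $\Psi$ be a state on $\cA\otimes\cE$ whose restriction $\varphi$ to $\cA$ is a $\delta$-ground state in $B_{2R}(x)$. Then
\begin{equation}\label{crit}
|\Psi(X)-(\varphi\otimes\Psi|_{\cE})(X)|\le\theta\|X\|
\qquad\text{for all }X\in\cA(B_R(x))\otimes\cE .
\end{equation}

\begin{ass}\label{ass}
Condition (C$_R$) holds for $R_0\le R\le R_0^K$.
\end{ass}

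\begin{rem}
(i) Let $\cE$ record which of two $\delta$-ground states in $B_{2R}(x)$ has been prepared. Then \eqref{crit} gives
\begin{equation}\label{close}
|\varphi_1(O)-\varphi_2(O)|\le2\theta\|O\|\qquad\text{for }O\in\cA(B_R(x)).
\end{equation}
Thus (C$_R$) is a local indistinguishability condition, required also in the presence of an auxiliary system. Only a fixed accuracy $\theta$ is asked for.

(ii) For a periodic Hamiltonian of finite range, Assumption~\ref{ass} consists of finitely many finite-dimensional problems. If it holds on $\Z^d$, it holds on all large tori compatible with the period.
\end{rem}

\section{Main Results}\label{sec:results}

\subsection{The Gap and Its Stability}

\begin{thm}\label{thm:gap}
There are positive constants $\theta,c_0,K,R_*$, depending only on $d$ and $b$, with the following property. Let $\|H\|_b\le2$, $R_0\ge R_*$ and $R_0^{-b/4}\le\delta\le1$, and suppose that Assumption~\ref{ass} holds. Then:
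\begin{enumerate}
\item[(i)] $H$ has a unique ground state $\omega$.
\item[(ii)] The state $\omega$ has a gap $c_0\delta$.
\item[(iii)] There are a semigroup $\cT_t$, generated by a sum of quasi-local Lindblad operators, and a time $t_*$, bounded by a fixed power of $R_0$, such that
\[
\|\cT_t(X)-\omega(X)\|\le8|\Lambda|\,\|X\|\,2^{-t/t_*}
\]
for every even self-adjoint $X\in\cA(\Lambda)$.
\end{enumerate}
\end{thm}

The proof occupies Secs.~\ref{sec:lower}--\ref{sec:gap}. The constants do not depend on the size of the torus or on the number of modes per site.

\begin{thm}\label{thm:stable}
Let $R_0$ and $\delta$ be as in Theorem~\ref{thm:gap}. Suppose that $\|H\|_b\le1$ and that Assumption~\ref{ass} holds with $2\delta$ in place of $\delta$. Then $H+V$ satisfies the hypotheses of Theorem~\ref{thm:gap} whenever
\[
\|V\|_b\le\delta R_0^{-Kd-1}.
\]
In particular, $H+V$ has a unique ground state, with a gap $c_0\delta$.
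\end{thm}

\begin{cor}\label{cor:hall}
Let $\LL$ be a two-dimensional torus with $L\ge10R_0^K$. Let $H$ satisfy the hypotheses of Theorem~\ref{thm:gap}. Assume that each $h_{x,r}$ conserves the particle number, and that $h_{x,r}=0$ for $r>R_0$. Then, for all twisted boundary conditions, the ground state is unique and has a gap $c_0\delta$. The Chern number of the ground states over the torus of twists is constant along every continuous path of such Hamiltonians.
\end{cor}

Both statements are proved in Sec.~\ref{sec:homotopy}.

\begin{rem}
(i) The Chern number in Corollary~\ref{cor:hall} is the averaged Hall conductance of \cite{NTW}. The corollary supplies the gap which is assumed there and in \cite{HM,BBDF}.

(ii) No symmetry is needed in Theorems~\ref{thm:gap} and~\ref{thm:stable}. Being unique, the ground state inherits every symmetry of the Hamiltonian.

(iii) There is no conflict with \cite{CPW}, since failure of the criterion does not show that a system is gapless. For example, the toric code violates \eqref{close}, because an isolated anyon cannot be removed by a local operation. We have not tried to make $K$ and $R_*$ small enough for numerical use.

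(iv) Several ingredients of the proof come from earlier work. Local energy minimization characterizes ground states \cite{BR}, and its approximate form was studied in \cite{CHPZ}. Lindblad operators which only lower the energy appear in \cite{DCL}, and the windowed Fourier transform of Sec.~\ref{sec:cert} appears in \cite{CKBG}. The filtered energy density is that of \cite{KitaevH}. The contraction of oscillations in Sec.~\ref{sec:gap} follows the classical theory \cite{DoSh,SZ}, and Lemma~\ref{lem:heal} is a decoupling argument as in \cite{SW}. In \cite{CLMP} rapid mixing is assumed and stability of the dynamics is deduced. Here rapid mixing is derived from a static condition.
\end{rem}

\subsection{Invertible Ground States}

Let $\LL=\Z^d$, with a fixed number of modes per site. An even state $\omega$ is \emph{invertible} (cf.\ \cite{KS}) if there are an even state $\omega'$ of a second such system, and a parity-preserving automorphism $\alpha$ of the two stacked systems, such that $(\omega\otimes\omega')\circ\alpha$ is the Fock vacuum $\Omega$. We require that $\alpha$ and $\alpha^{-1}$ map single-site operators to operators with uniform stretched-exponential tails. With $n_x$ the particle number at $x$, we set
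\begin{equation}
W=\sum_xW_x,\qquad W_x:=(\mathrm{id}\otimes\omega')(\alpha(n_x)).
\end{equation}
Then $W_x\ge0$ and $\omega(W_x)=0$.

\begin{thm}\label{thm:inv}
Let $\omega$ be an invertible ground state of $H$ with a gap. Suppose that $\omega$ is also a ground state of $H-\varepsilon W$ for some $\varepsilon>0$. Then for every $\theta>0$ there is $\delta>0$ such that {\rm (C$_R$)} holds for all large $R$.
\end{thm}

The proof is given in Sec.~\ref{sec:inv}.

\begin{rem}
(i) The terms of $W$ annihilate $\omega$. Hence the hypothesis fails only at a level crossing, where an arbitrarily weak perturbation leaves $\omega$ an eigenstate but makes it cease to be a ground state. Together, Theorems~\ref{thm:stable} and~\ref{thm:inv} show that stability in the single direction $-W$ implies stability in all directions.

(ii) For every $H$ with a gapped invertible ground state, and every $\varepsilon>0$, the Hamiltonian $H+\varepsilon W$ satisfies the hypothesis. It has finite norm, possibly for a smaller $b$. In this sense the criterion holds densely in every invertible phase.

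(iii) Let $H$ be quadratic, in any symmetry class and with any bounded disorder. Assume that its one-particle Hamiltonian decays exponentially and has no spectrum in $(-\varepsilon,\varepsilon)$. The ground state is invertible, with $\omega'$ the ground state of $-H$ and $\alpha$ a Bogoliubov transformation \cite{KitaevH,HastingsFF}. In this case $W$ is the number of quasiparticles, so the hypothesis holds. The stability of the gap at weak coupling \cite{HastingsFF,DS,Koma} is thus recovered as a special case.
\end{rem}

\section{Lowering Operators}\label{sec:lower}

\subsection{Conventions}\label{sec:conv}

Throughout Secs.~\ref{sec:lower}--\ref{sec:gap} we assume the hypotheses of Theorem~\ref{thm:gap}, and we fix one ground state $\omega$. We write $X\lesssim Y$ if $X\le R_0^CY$ with $C$ depending only on $d$ and $b$. A quantity is \emph{negligible}, or $\negl$, if it decays faster than every power of $R_0$, uniformly in $H$ and $\delta$.

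The constants are chosen in the following order. First, $K\ge2$ is fixed in Sec.~\ref{sec:heal} in terms of the exponents $C$. Next, an exponent $q$ is fixed in Sec.~\ref{sec:energy}. Then $\theta\le1/100$ is fixed in Sec.~\ref{sec:amp}, and finally $R_*$. Constants depending on $K$, $q$ or $\theta$ are absorbed into one power of $R_0$. We set
\[
\eta=R_0^{-q},\qquad\sigma_1=\theta\delta/6,\qquad\sigma=c_1\theta\sigma_1=:c_0\delta ,
\]
where $c_1$ is a small absolute constant.

For a kernel $k$ we write $k(\tau)X=\int k(t)\tau_t(X)\,dt$ and $\hat k(E)=\int k(t)e^{iEt}dt$. We say that $X$ has \emph{frequencies in} a closed set $I$ if $k(\tau)X=0$ whenever $\hat k$ vanishes near $I$. Such an operator changes the energy by amounts in $I$. All our kernels satisfy
\begin{equation}\label{kernel}
|k(t)|\lesssim\exp(-c|\sigma t|^{1/2}).
\end{equation}
This holds when $\hat k$ is built from compactly supported Gevrey-2 cutoffs which vary on scales at least $\sigma$, and whose supports have length $\lesssim1$.

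A \emph{column} $\bB=(B_i)$ is a family of even or odd operators, indexed by a finite union of points and intervals. We write $\bB^*X\bB$ for the sum or integral of $B_i^*XB_i$, and $\|\bB\|^2=\|\bB^*\bB\|$. A column is \emph{localized at $x$} if $\|\bB\|\lesssim1$ and, for each $r\ge R_0^3$, its distance from some column supported in $B_r(x)$ is $\lesssim\exp(-cr^{3b/8})$. By Appendix~\ref{app:filter}, filters satisfying \eqref{kernel} preserve this property. A column is \emph{lowering} if its frequencies lie in $[-M,-\sigma]$ for some $M\lesssim1$. In the GNS representation of any ground state, a lowering column annihilates the spectral subspace for $[0,\sigma)$.

\subsection{An Operator Form of the Criterion}\label{sec:cert}

\begin{lem}\label{lem:cert}
Let $R_0\le R\le R_0^2$, and let $O\in\cA(B_R(x))$ be even and self-adjoint with $\|O\|\le1$. There is a lowering column $\bB$, localized at $x$, such that
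\begin{equation}\label{cert}
\pm(O-\omega(O))\le5\theta+\bB^*\bB .
\end{equation}
It lies within a negligible distance of a column supported in $B_{3R}(x)$.
\end{lem}

\begin{proof}
It suffices to treat the upper sign, since the columns for $O$ and $-O$ can be joined. By \eqref{close}, every state $\varphi$ satisfies
\[
\varphi(O)-\omega(O)\le2\theta+\frac2\delta\sup_{\bA}\varphi(\Delta_{\bA}),
\]
where $\bA$ runs over the operations in $B_{2R}(x)$. Indeed, the supremum is nonnegative, and the inequality is trivial if it exceeds $\delta$. The operators $\Delta_{\bA}$ form a compact convex set. The minimax theorem therefore gives a single operation with
\begin{equation}\label{minimax}
O-\omega(O)\le2\theta+(2/\delta)\Delta_{\bA}.
\end{equation}

Let $g$ be a fixed real, even, $L^2$-normalized function, rescaled so that $\hat g$ is a Gevrey function supported in $[-\sigma_1,\sigma_1]$. Set $p=g^2$, and
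\[
\bA_t=g(t)\tau_t(\bA),\qquad\bA(\nu)=(2\pi)^{-1/2}\int e^{-i\nu t}\bA_t\,dt .
\]
The frequencies of $\bA(\nu)$ lie in $[\nu-\sigma_1,\nu+\sigma_1]$. We have $\tau_t([\bA,H])=i\partial_t\tau_t(\bA)$, $\bA^*\bA=1$ and $\int gg'=0$. Hence Plancherel's theorem gives
\[
p(\tau)\Delta_{\bA}=\int\bA_t^*\,i\partial_t\bA_t\,dt=-\int\nu\,\bA(\nu)^*\bA(\nu)\,d\nu .
\]
It also gives $\int\bA(\nu)^*\bA(\nu)d\nu=1$ and, because $\|[\bA,H]\|\lesssim1$, the bound $\int\nu^2\bA(\nu)^*\bA(\nu)d\nu\lesssim1$. If $M$ is a suitable power of $R_0$, the region $\nu<-M$ contributes at most $\sigma_1$. Thus
\[
p(\tau)\Delta_{\bA}\le3\sigma_1+M\int_{-M}^{-2\sigma_1}\bA(\nu)^*\bA(\nu)\,d\nu .
\]
Apply the positive unital map $p(\tau)$ to \eqref{minimax}. We obtain
\begin{equation}\label{averaged}
p(\tau)O-\omega(O)\le3\theta+\bB_1^*\bB_1 ,
\end{equation}
where $\bB_1$ is a lowering column.

It remains to bound $X=O-p(\tau)O$. Let $\chi$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\hat k_a(E)=\chi(E/a)$. Then
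\[
X=k_\sigma(\tau)X+\bigl(X-k_M(\tau)X\bigr)+X_-+X_-^*,
\]
where $X_-$ has frequencies in $[-2M,-\sigma]$. Since $\|(1-\tau_t)k_\sigma(\tau)O\|\le C\sigma|t|$, the first term has norm at most $C\sigma/\sigma_1$. This is at most $\theta/2$ for small $c_1$. The second term has norm at most $C\|[H,O]\|/M$, which is at most $\theta/2$ after increasing $M$. Finally, $X_-+X_-^*\le\theta+X_-^*X_-/\theta$. Adding these bounds to \eqref{averaged} proves \eqref{cert}, with $\bB=(\bB_1,\theta^{-1/2}X_-)$.

Both parts of $\bB$ are obtained by filtering columns supported in $B_{2R}(x)$. The locality statements follow from Appendix~\ref{app:filter}.
\end{proof}

\subsection{Amplification}\label{sec:amp}

The accuracy $\theta$ is improved by applying the criterion repeatedly, at growing scales.

\begin{lem}\label{lem:amp}
Given $q$, let $\theta$ be small enough. Let $O\in\cA(B_{R_0}(x))$ be even and self-adjoint with $\|O\|\le1$. There are a contraction $G\in\cA$ and a lowering column $\bB$, localized at $x$, such that
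\[
\|G^*(O-\omega(O))G\|\le\eta,\qquad(1-G)^*(1-G)\le\bB^*\bB+\negl .
\]
\end{lem}

\begin{proof}
Set $O_0=O-\omega(O)$ and $n=\lfloor\log_3R_0\rfloor$. Suppose that $O_j$ is even, self-adjoint and supported in $B_{3^jR_0}(x)$, where $j<n$. Apply Lemma~\ref{lem:cert} to $O_j/\|O_j\|$. Call the resulting column $\bB_j$, and its strictly local approximation $\bB_j'$. Let $F_j$ be the spectral projection of $\bB_j'^*\bB_j'$ for $[0,\theta]$, and set $O_{j+1}=F_jO_jF_j$. If $O_j=0$, take $F_j=1$ and $\bB_j=0$.

The operator $O_{j+1}$ is supported in $B_{3^{j+1}R_0}(x)$, and
\[
\|O_{j+1}\|\le7\theta\|O_j\|+|\omega(O_j)|,\qquad1-F_j\le2\theta^{-1}\bB_j^*\bB_j+\negl .
\]
Since $\omega(\bB_j^*\bB_j)=0$, all the numbers $\omega(1-F_j)$ are negligible. So are all the $\omega(O_j)$, because $\omega(O_0)=0$. It follows that $\|O_n\|\le2(7\theta)^n+\negl$, which is at most $\eta$ for small $\theta$.

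Take $G=F_0F_1\cdots F_{n-1}$. Then $G^*O_0G=O_n$, and $\|(1-G)\xi\|\le\sum_j\|(1-F_j)\xi\|$ for every vector $\xi$. The lemma follows with $\bB=(2n/\theta)^{1/2}(\bB_0,\dots,\bB_{n-1})$.
\end{proof}

Let $f$ be a real even kernel with $\hat f(0)=1$ and with $\hat f$ supported in $[-\sigma/2,\sigma/2]$. We define the filtered energy density
\begin{equation}\label{Y}
Y_x:=f(\tau)h_x-\omega(h_x).
\end{equation}
It is localized at $x$, it lies within a negligible distance of $\cA(B_{R_0}(x))$, and $\omega(Y_x)=0$. By Appendix~\ref{app:filter},
\begin{equation}\label{sameH}
\sum_y[Y_y,X]=[H,X]
\end{equation}
for local and for localized $X$.

\begin{lem}\label{lem:Y}
For each $x$ there is a lowering column $\bB_x$, localized at $x$, such that $D_x:=\bB_x^*\bB_x$ satisfies
\begin{equation}\label{Ybound}
Y_x^2\lesssim D_x+\eta,\qquad\pm Y_x\lesssim D_x+\eta^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
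Let $\psi$ be the GNS vector of $\omega$. Both $\psi$ and $Y_x\psi$ have energy below $\sigma$, so lowering columns annihilate them. Apply Lemma~\ref{lem:amp} to a normalized local approximation of $Y_x$. The contraction fixes both vectors up to negligible errors. Hence $\langle Y_x\psi,Y_x\psi\rangle\lesssim\eta\|Y_x\psi\|$, that is, $\omega(Y_x^2)\lesssim\eta^2$.

Now apply Lemma~\ref{lem:amp} in the same way to $Y_x^2$, and call the resulting objects $G$ and $\bB_x$. Then $\|Y_xG\|^2\lesssim\eta$. The first bound follows by writing $Y_x=Y_xG+Y_x(1-G)$. The second follows from $\|Y_x-(1-G)^*Y_x(1-G)\|\lesssim\eta^{1/2}$.
\end{proof}

\section{Cooling Dynamics}\label{sec:cool}

\subsection{The Generator}

Let $\chi_-$ be a cutoff which equals $1$ near the frequencies of $\bB_x$ and vanishes for $E\ge-3\sigma/4$. For $s\ge0$, let $\bB_x(s)$ be $\bB_x$ filtered with the multiplier $e^{sE}\chi_-(E)$. Then
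\[
\bB_x(0)=\bB_x,\qquad\partial_s\bB_x(s)=[H,\bB_x(s)].
\]
On the support of $\chi_-$, the $j$-th derivative of $e^{sE}$ is at most $j!(12/\sigma)^je^{-2\sigma s/3}$. Hence the kernel obeys \eqref{kernel} with the additional factor $e^{-2\sigma s/3}$. It follows that
\[
\bJ_x:=\bigl(e^{\sigma s/2}\bB_x(s)\bigr)_{s\ge0}
\]
is a lowering column localized at $x$. We define
\begin{equation}
\cL_x(X):=\tfrac12\{\bJ_x^*\bJ_x,X\}-\bJ_x^*X\bJ_x,\qquad\cL:=\sum_x\cL_x .
\end{equation}
For self-adjoint $X$ we have $\cL_x(X)=\operatorname{Re}\bJ_x^*[\bJ_x,X]$, where $\operatorname{Re}Z=(Z+Z^*)/2$. An integration by parts gives the exact identity
\begin{equation}\label{dissip}
\cL_x(H)=-\frac12\int_0^\infty e^{\sigma s}\partial_s\bigl(\bB_x(s)^*\bB_x(s)\bigr)ds
=\frac12D_x+\frac\sigma2\bJ_x^*\bJ_x .
\end{equation}

The dynamics acts on even operators. In order to reach odd operators as well, we adjoin one \emph{spectator} fermion mode. It does not occur in $H$ or $\cL$, and it counts as lying outside every ball. Let $\EE_\Lambda$ be the trace-preserving conditional expectation which removes the modes in $\Lambda\subset\LL$. We set
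\[
\osc_y(X):=\|X-\EE_{\{y\}}X\|,\qquad\text{so that}\qquad\|X-\EE_\Lambda X\|\le\sum_{y\in\Lambda}\osc_y(X).
\]

\begin{lem}\label{lem:LR}
On even operators, the limit $\cT_t=\lim_{\Lambda\nearrow\LL}\exp(-t\sum_{x\in\Lambda}\cL_x)$ exists, and it is a semigroup of unital positive contractions. If $X$ is even and supported outside $B_r(y)$, then
\begin{equation}\label{LR}
\osc_y(\cT_tX)\le2\|X\|\exp\bigl(R_0^Ct-(r/R_0^3)^{b/3}\bigr).
\end{equation}
\end{lem}

The proof is given in Appendix~\ref{app:LR}. For a functional $\varphi$ we write $\varphi\cT_t$ for $\varphi\circ\cT_t$, extended by zero to odd operators.

\subsection{Decay of the Local Energy}\label{sec:energy}

\begin{lem}\label{lem:cool}
There is a time $t_0\lesssim1$ with the following property. Given $K$, let $q$ be large enough. Then, for every state $\varphi$, every site $z$ and every $R\le R_0^K$, the state $\varphi\cT_{t_0}$ is a $(\delta/2)$-ground state in $B_{2R}(z)$.
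\end{lem}

\begin{proof}
Let $\rho=R_0^{K+1}$, and let $\ell\ge R_0^4$. We set
\[
w(y)=e^{-\dist(y,B_\rho(z))/\ell},\qquad|w|=\sum_yw(y),\qquad H_w=\sum_yw(y)Y_y .
\]
By \eqref{sameH},
\[
\cL(H_w)=\sum_xw(x)\cL_x(H)+\sum_{x,y}\bigl(w(y)-w(x)\bigr)\cL_x(Y_y).
\]
The pairs with $|x-y|>R_0^4$ contribute $\negl|w|$. For the other pairs we have $|w(y)-w(x)|\le2R_0^4\ell^{-1}\min\{w(x),w(y)\}$. Moreover, by \eqref{Ybound},
\[
\pm\cL_x(Y_y)=\pm\bigl(\operatorname{Re}\bJ_x^*\bJ_xY_y-\bJ_x^*Y_y\bJ_x\bigr)
\lesssim\bJ_x^*\bJ_x+Y_y^2\lesssim\bJ_x^*\bJ_x+D_y+\eta .
\]
Choose $\ell\lesssim1$ so large that the terms containing $\bJ_x^*\bJ_x$ and $D_y$ are absorbed by \eqref{dissip}. Then
\[
\cL(H_w)\ge\frac14\sum_xw(x)D_x-\eta|w| .
\]
Using the second bound in \eqref{Ybound}, we obtain, for both signs,
\begin{equation}\label{lyap}
\cL(H_w)\ge\pm\kappa H_w-\eta',\qquad\eta':=2\eta^{1/2}|w|,
\end{equation}
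where $\kappa^{-1}\lesssim1$.

The bounded function $u(t)=\varphi(\cT_tH_w)$ therefore satisfies $u'\le-\kappa|u|+\eta'$. If $u(0)<-\eta'/\kappa$, this would force $u(t)\to-\infty$. Since $\varphi$ is arbitrary, we conclude that
\begin{equation}\label{twosided}
H_w\ge-\eta'/\kappa,\qquad\cT_t(H_w)\le e^{-\kappa t}\|H_w\|+\eta'/\kappa .
\end{equation}
Take $t_0=R_0/\kappa$. Since $|w|\le C(\rho+\ell)^d$, we can choose $q$ so that $\eta'/\kappa\le\delta/8$. By \eqref{twosided}, no operation lowers the expectation of $H_w$ in $\varphi\cT_{t_0}$ by more than $\delta/4+\negl$.

Finally, let $\bA$ be an operation in $B_{2R}(z)$. Because $w=1$ on $B_\rho(z)$, the identity \eqref{sameH} gives $\Delta_{\bA}=H_w-\bA^*H_w\bA+\negl$. This proves the lemma.
\end{proof}

\section{Uniqueness of the Ground State and the Gap}\label{sec:gap}

\subsection{Healing of Local Disturbances}\label{sec:heal}

The next lemma is the only place where an auxiliary system larger than a classical bit is needed.

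\begin{lem}\label{lem:heal}
Let $R_0\le R\le R_0^K$. Let $\varphi_1,\varphi_2$ be even states of the system with its spectator, both $(\delta/2)$-ground states in $B_{2R}(y)$. Suppose that their restrictions to the exterior of $B_R(y)$ differ by at most $\epsilon$ in norm. Then
\[
\|\varphi_1-\varphi_2\|\le2(\epsilon+4\theta)^{1/2}.
\]
\end{lem}

\begin{proof}
It suffices to prove the bound on a large finite box together with the spectator. Outside the box we replace both states by the trace. They remain $\delta$-ground states in $B_{2R}(y)$ if the box is large enough.

Let $\xi_1,\xi_2$ be purifications on the box, with a common auxiliary algebra $\cE$. The even part of the commutant of $\cA(B_R(y))$ consists of the even operators of the exterior. Since the states are even, they differ by at most $\epsilon$ on the whole commutant. By Uhlmann's theorem, there is a unitary $u\in\cA(B_R(y))\otimes\cE$ with $|\langle\xi_2,u\xi_1\rangle|\ge1-\epsilon/2$.

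Add a qubit to the auxiliary system, and consider the vector
\[
\bigl(\xi_1\otimes|1\rangle+\xi_2\otimes|2\rangle\bigr)/\sqrt2 .
\]
Its restriction to $\cA$ is the $\delta$-ground state $\varphi=(\varphi_1+\varphi_2)/2$. We apply \eqref{crit} to $X=u\otimes|2\rangle\langle1|$, and obtain
\[
|\langle\xi_2,u\xi_1\rangle-\langle\xi_2,v\xi_1\rangle|\le2\theta,\qquad v:=(\varphi\otimes\mathrm{id})(u).
\]
The contraction $v$ acts only on the auxiliary system. Hence the fidelity $F$ of $\varphi_1$ and $\varphi_2$ is at least $1-\epsilon/2-2\theta$. The lemma follows from $\|\varphi_1-\varphi_2\|\le2(1-F^2)^{1/2}$.
\end{proof}

By \eqref{LR}, there is a length $\ell_1$, with $R_0\le\ell_1\lesssim1$, such that the right-hand side of \eqref{LR} is negligible for $t=t_0$ and $r\ge\ell_1$. We now fix $K\ge2$ so that $R_0\ell_1\le R_0^K$.

\begin{lem}\label{lem:forget}
Let $t_*=\lfloor R_0\rfloor t_0$. For every even state $\varphi$ and every site $y$,
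\[
\|(\varphi-\varphi\circ\EE_{\{y\}})\cT_{t_*}\|=\negl .
\]
\end{lem}

\begin{proof}
Let $\mu$ be an even Hermitian functional which vanishes on the exterior of $B_\rho(y)$, where $\rho+\ell_1\le R_0^K$. Its Jordan decomposition has the form $\mu=\frac12\|\mu\|(\varphi_1-\varphi_2)$, where the even states $\varphi_1,\varphi_2$ agree on that exterior. By \eqref{LR}, the states $\varphi_i\cT_{t_0}$ agree outside $B_{\rho+\ell_1}(y)$ up to a negligible error. Lemmas~\ref{lem:cool} and~\ref{lem:heal}, with $R=\rho+\ell_1$ and $\theta\le1/100$, give
\[
\|\mu\cT_{t_0}\|\le\|\mu\|/4 .
\]
Furthermore, $\mu\cT_{t_0}$ differs by $\negl\|\mu\|$ from $(\mu\cT_{t_0})\circ(1-\EE_{B_{\rho+\ell_1}(y)})$. The latter functional vanishes on the exterior of $B_{\rho+\ell_1}(y)$. Starting from $\rho=0$, we repeat this step $\lfloor R_0\rfloor$ times.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

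Let $\mu=(\varphi-\varphi\circ\EE_{\{y\}})\cT_{t_*}$, and let $X$ be even and self-adjoint. With $B_{-1}(y)=\emptyset$, we have
\[
\mu(X)=\sum_{r\ge0}\mu\bigl(\EE_{B_{r-1}(y)}X-\EE_{B_r(y)}X\bigr).
\]
The $r$-th operator is supported outside $B_{r-1}(y)$. Its norm is at most the sum of $\osc_z(X)$ over $|z-y|=r$. On such operators, $\mu$ is bounded both by Lemma~\ref{lem:forget} and by \eqref{LR}. Taking the supremum over $\varphi$, we obtain
\[
\osc_y(\cT_{t_*}X)\le\sum_za(|y-z|)\osc_z(X).
\]
Here $a(r)$ is negligible for all $r$, and it decays as a stretched exponential beyond a fixed power of $R_0$. Hence $\sum_ya(|y-z|)\le1/2$ for large $R_0$. Iterating, we find
\begin{equation}\label{contract}
\|\cT_{mt_*}X-\EE_{\LL}\cT_{mt_*}X\|\le\sum_y\osc_y(\cT_{mt_*}X)\le2^{-m}\sum_y\osc_y(X).
\end{equation}

Call a state $\varphi$ on $\cA$ \emph{dark} if $\varphi(\bJ_x^*\bJ_x)=0$ for all $x$. By the Schwarz inequality, a dark state vanishes on $\cL_x(X)$, so it is stationary. Every ground state is dark.

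For even $X\in\cA(\Lambda)$, the operator $\EE_\LL\cT_{mt_*}X$ is a scalar, and $\sum_y\osc_y(X)\le2|\Lambda|\|X\|$. Since $\omega$ is stationary and $\cT_t$ is a contraction, \eqref{contract} gives (iii). In particular, all dark states agree with $\omega$ on even operators.

Next, let $Z\in\cA$ be local, odd and self-adjoint, and let $\gamma$ be a Majorana operator of the spectator. Then $\cT_t(i\gamma Z)=i\gamma Z_t$, with $Z_t\in\cA$ odd. The equation for $Z_t$ has the Lindblad form, except for a sign in the terms $J^*Z_tJ$ with $J$ odd. Hence $\varphi(Z_t)=\varphi(Z)$ in every dark state. Since $\EE_\LL(i\gamma Z_t)=0$, the bound \eqref{contract} gives $Z_t\to0$. Thus $\varphi(Z)=0$.

We have shown that $\omega$ is the only dark state, which proves (i). A unique ground state is pure \cite{BR}, so its GNS representation is irreducible. Every unit vector in the spectral subspace for $[0,\sigma)$ defines a dark state. It therefore defines $\omega$, and is a multiple of the cyclic vector. Since $\sigma=c_0\delta$, this proves (ii). \qed

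\section{Homotopy Argument}\label{sec:homotopy}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $R\le R_0^K$, and let $\bA$ be an operation in $B_{2R}(x)$. Only the terms of $V$ which meet this ball contribute to $\bA^*[\bA,V]$. Hence
\[
\|\bA^*[\bA,V]\|\le C\|V\|_bR^d\le\delta
\]
for large $R_*$. A $\delta$-ground state of $H+V$ in $B_{2R}(x)$ is thus a $2\delta$-ground state of $H$ there. It follows that $H+V$ satisfies Assumption~\ref{ass}. Also $\|H+V\|_b\le2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
The terms which meet $B_{2R}(x)$ lie in $B_{2R+2R_0}(x)$, and this ball does not wind around the torus. On it, the twist is removed by a product of on-site gauge transformations. Such a transformation preserves (C$_R$) and the norms of the terms. Hence Theorem~\ref{thm:gap} applies for every twist.

The ground-state projection of a matrix with a simple lowest eigenvalue depends continuously on the matrix. The ground states therefore form a line bundle over the product of the torus of twists and the parameter interval of the path. The Chern number of its restriction to the torus of twists is independent of the parameter.
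\end{proof}

\section{Invertible Ground States}\label{sec:inv}

We prove Theorem~\ref{thm:inv}. In this section constants may depend on $H$, $\alpha$ and $\varepsilon$, and $o(1)$ refers to $R\to\infty$, uniformly in the center $x$ and in the state.

Define $Y_y$ by \eqref{Y}, with $\hat f$ supported inside the gap. Then $Y_y$ annihilates the GNS vector of $\omega$, and \eqref{sameH} holds. The operators $\tilde Y_y=\alpha^{-1}(Y_y)$ and $\tilde W_y=\alpha^{-1}(W_y)$ are even and self-adjoint, have rapidly decaying tails, and annihilate the vacuum $\Omega$.

For an even operator $T$, let $T_\Lambda$ be obtained by taking the vacuum expectation of the modes outside $\Lambda$. If $T$ annihilates $\Omega$, so does $T_\Lambda$. By telescoping over the balls $B_r(y)$, we write each $\tilde Y_y$ and $\tilde W_y$ as a sum of strictly local self-adjoint pieces which annihilate $\Omega$ and whose norms decay rapidly. Such a piece $T$, with support $S$, obeys
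\[
\pm T\le\|T\|\sum_{z\in S}n_z .
\]
If $S$ lies inside $\Lambda$ or inside $\Lambda^c$, then $T=T_\Lambda+T_{\Lambda^c}$. Otherwise we apply the last inequality to $T$, $T_\Lambda$ and $T_{\Lambda^c}$.

Take $\Lambda=B_\rho(x)$, and set $Q=\sum_y(\tilde Y_y-\varepsilon\tilde W_y)$. The state $\omega\otimes\omega'$ is a ground state of $H-\varepsilon W$ acting on the first system. Hence $Q_\Lambda\ge0$. Summing the bounds for the pieces which cross the boundary of $\Lambda$, we find
\[
Q-Q_{\Lambda^c}\ge-N_\rho,\qquad
\sum_y\bigl(\tilde W_y-(\tilde W_y)_{\Lambda^c}\bigr)\ge\sum_{y\in\Lambda}\tilde W_y-N_\rho .
\]
Here $N_\rho=\sum_zF\bigl(\bigl||z-x|-\rho\bigr|\bigr)n_z$, with a rapidly decreasing function $F$. Therefore
\begin{equation}\label{cut}
\sum_y\bigl(\tilde Y_y-(\tilde Y_y)_{\Lambda^c}\bigr)\ge\varepsilon\sum_{y\in\Lambda}\tilde W_y-(1+\varepsilon)N_\rho .
\end{equation}

Let $\varphi$ be a $\delta$-ground state in $B_{2R}(x)$, and let $\rho\le1.9R$. We evaluate \eqref{cut} in the state $(\varphi\otimes\omega')\circ\alpha$. In this state both $n_y$ and $\tilde W_y$ have the expectation $p_y:=\varphi(W_y)\ge0$.

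The left-hand side becomes the energy extracted by the following procedure: adjoin $\omega'$, reset $\Lambda$ to the vacuum in the frame given by $\alpha$, and discard the second system. By Appendix~\ref{app:filter}, the Kraus column of the transformed reset lies within $O(R^{-\infty})$ of a column supported in $B_{2R}(x)$. After normalizing this column and taking the expectation in $\omega'$, we obtain an operation in $B_{2R}(x)$. Hence the left-hand side is at most $\delta+o(1)$.

Set $P(\rho)=\sum_{y\in B_\rho(x)}p_y$, and average the resulting inequality over $m=\lfloor\sqrt R\rfloor$ consecutive radii. This gives
\[
\varepsilon P(\rho)\le\delta+o(1)+\frac Cm\,P(\rho+2m).
\]
We iterate $2d+1$ times and use $P(2R)\le CR^d$. The result is
\[
P(3R/2)\le2\delta/\varepsilon+o(1).
\]

Now let $\Psi$ be an extension of $\varphi$ as in (C$_R$). In the state $(\Psi\otimes\omega')\circ\alpha$, the probability of finding any particle in $B_{3R/2}(x)$ is at most $P(3R/2)$. On that ball together with $\cE$, the state is therefore within $2P(3R/2)^{1/2}$ of the product of the vacuum and a state on $\cE$. Up to an error $o(1)$, the map $\alpha^{-1}$ sends $\cA(B_R(x))\otimes\cE$ into this algebra. A state which is close to some product state is at most three times as far from the product of its marginals. Thus \eqref{crit} holds with the constant $6(2\delta/\varepsilon)^{1/2}+o(1)$. This is less than $\theta$ for small $\delta$ and large $R$. \qed

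\appendix

\section{Locality of Filtered Operators}\label{app:filter}

We use the Lieb--Robinson bound in the following form \cite{NSY1,NSYf}. Let $\|H\|_b\le2$ and $X\in\cA(\Lambda)$, and let $\tau^{(r)}_t$ be generated by the terms of $H$ contained in $B_r(\Lambda)$. Then
\begin{equation}\label{HLR}
\|\tau_t(X)-\tau^{(r)}_t(X)\|\le C|\Lambda|\,\|X\|\,e^{C|t|-cr^b},
\end{equation}
where $C$ and $c$ depend only on $d$ and $b$. The bound is unchanged when an inert auxiliary system is adjoined. Hence it also holds for columns.

Let $k$ satisfy \eqref{kernel}, and let $r\ge R_0/2$. We use \eqref{HLR} for $|t|\le c'r^b$ and the trivial bound for larger times. Since $\sigma\ge cr^{-b/4}$, the operator $k(\tau)X$ differs from an operator supported in $B_r(\Lambda)$ by
\[
\lesssim|\Lambda|\,\|X\|\exp(-cr^{3b/8}).
\]
The same holds for the column $(k(t)\tau_t(X))_t$. It remains true after a Fourier transform in $t$ and a restriction of the range of $\nu$, because these are contractions acting only on the index. For a localized $X$, we first approximate $X$ in the ball of radius $r/2$. These observations give the locality statements of Secs.~\ref{sec:lower} and~\ref{sec:cool}.

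To prove \eqref{sameH}, note that
\[
\sum_y[\tau_t(h_y),X]=\tau_t\bigl([H,\tau_{-t}(X)]\bigr)=[H,X].
\]
By \eqref{HLR}, the sum converges absolutely, with at most polynomial growth in $t$. It remains to integrate against $f$.

Finally, consider the automorphism $\alpha$ of Sec.~\ref{sec:inv}. Let $X$ be an even or odd operator supported in $\Lambda$, possibly with matrix coefficients. Let $u$ be a product of Majorana operators at a site $z$. The graded commutator of $\alpha(X)$ with $u$ has the same norm as that of $X$ with $\alpha^{-1}(u)$. Hence it decays rapidly in $\dist(z,\Lambda)$, uniformly for $\|X\|\le1$. Averaging over $u$ bounds $\osc_z(\alpha(X))$ in the same way. Summing over $z\notin B_r(\Lambda)$ gives the approximation used in Sec.~\ref{sec:inv}. The same argument applies to $\alpha^{-1}$.

\section{Proof of Lemma~\ref{lem:LR}}\label{app:LR}

The argument is the one for Lindblad dynamics in \cite{Poulin,NVZ}, adapted to odd jump operators. Set $\beta=b/3$. For $r\ge R_0^3$, let $\cL_x^{(r)}$ be defined by the approximation of $\bJ_x$ in $B_r(x)$. For smaller $r$, set $\cL_x^{(r)}=0$. Then $\cL_x=\sum_r\cL_{x,r}$, where $\cL_{x,r}=\cL_x^{(r)}-\cL_x^{(r-1)}$. The first nonzero term has norm $\lesssim1$, and the later ones have norm at most $e^{-r^\beta}$.

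The map $\cL_{x,r}$ vanishes on even operators supported outside $B_r(x)$. Hence, for even $X$,
\begin{equation}\label{Lxr}
\|\cL_{x,r}X\|\le\|\cL_{x,r}\|\sum_{z\in B_r(x)}\osc_z(X).
\end{equation}

Fix a finite set $\Lambda$, and let $X_t=e^{-t\cL_\Lambda}X$, where $\cL_\Lambda=\sum_{x\in\Lambda}\cL_x$. For a site $y$, set $\cL^y=\sum_{x\in\Lambda}\cL_x^{(|x-y|-1)}$. This is a Lindblad operator whose jump operators avoid $y$. Thus $e^{-t\cL^y}$ is a contraction which commutes with $\EE_{\{y\}}$. Duhamel's formula and \eqref{Lxr} give
\[
\osc_y(X_t)\le\osc_y(X)+2\int_0^t\sum_zk(y,z)\osc_z(X_s)\,ds ,
\]
where $k(y,z)$ is the sum of $\|\cL_{x,r}\|$ over the balls $B_r(x)$ containing both $y$ and $z$. We have
\[
\sum_zk(y,z)\exp\bigl((|y-z|/R_0^3)^\beta\bigr)\lesssim1 .
\]
Since $r\mapsto r^\beta$ is subadditive, Gronwall's inequality gives \eqref{LR}, uniformly in $\Lambda$.

For local $X$, the bounds \eqref{LR} and \eqref{Lxr} imply that $\sum_{x\notin\Lambda}\|\cL_xX_s\|\to0$ as $\Lambda\nearrow\LL$, uniformly for bounded $s$. By Duhamel's formula, $X_t$ converges. The limit extends by continuity to all even operators, and it has the stated properties. Passing to the limit also gives
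\[
\cT_tX=X-\int_0^t\cT_s(\cL X)\,ds\qquad\text{whenever}\quad\sum_x\|\cL_xX\|<\infty .
\]
This is the identity used for $H_w$ in Sec.~\ref{sec:energy}. \qed

\end{document}
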